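\documentclass[10pt,reqno,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\divrg}{\mathrm{div}\,}
\newcommand{\cof}{\mathrm{cof}\,}
\newcommand{\sym}{\mathrm{sym}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title{Exact shielding and nonuniqueness for inverse problems\\ in isotropic plates and plane elasticity}
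\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a thin plate made of one homogeneous material, whose thickness is measurable and lies between two positive constants. We prove that the thickness can be chosen, in an arbitrarily narrow ring around a polygon $D$, so that no load or boundary datum applied outside the ring bends $D$. As a consequence, the Winkler subgrade coefficient under $D$ is not determined by the deflections due to all such loads. Moreover, Calder\'on's problem has a negative answer for isotropic plates and for the plane Lam\'e system with bounded measurable, uniformly positive coefficients.
\end{abstract}

\section{Introduction}

A slab foundation covers the soil on which it rests, so the stiffness of that soil has to be inferred from the way the slab bends. In Winkler's model the soil reacts with a pressure $kw$, $k\ge0$, proportional to the deflection $w$. For a clamped slab with middle surface $\Omega\subset\R^2$, subject to a load $f$, the Kirchhoff--Love theory gives
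\begin{equation}\label{direct}
\left\{\begin{array}{ll}
\divrg(\divrg(\PP\nabla^2w))+kw=f, & \text{in }\Omega,\\[2pt]
w=\frac{\partial w}{\partial n}=0, & \text{on }\partial\Omega,
\end{array}\right.
\end{equation}
where $\PP=\frac{h^3}{12}\C$, $h$ is the thickness and $\C$ is the elasticity tensor. Alessandrini, Morassi, Rosset and Vessella \cite{AMRV} proved that the deflection produced by one concentrated force determines $k$, with H\"older stability. Their proof rests on unique continuation. It requires at least $\PP\in W^{2,\infty}$, together with a structural condition which isotropic materials satisfy. Regularity plays the same role in the results on nanoplates \cite{AMRSV} and on the detection of inclusions \cite{MRV}.

The direct problem only needs $\PP$ to be bounded and strongly convex, which is the natural class for ribbed or composite slabs. In this paper we ask whether one can always see through such a plate. For the conductivity equation in the plane the answer is yes: Astala and P\"aiv\"arinta \cite{AP} solved Calder\'on's problem for all bounded measurable, uniformly positive scalar coefficients. The corresponding problem for plates was studied by Ikehata \cite{Ik}, and it is linked by the Airy function to the one for the plane Lam\'e system. For the latter, uniqueness was proved for smooth moduli close to constants by Nakamura and Uhlmann \cite{NU}, and for general smooth moduli by Imanuvilov and Yamamoto \cite{IY}. Unique continuation holds if the shear modulus is Lipschitz \cite{LNUW}. To our knowledge, the inverse problem with bounded measurable moduli has remained open.

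Our main result, Theorem \ref{main}, gives a negative answer, even when $\C$ is constant and isotropic and only the thickness varies. Around a polygon $D$, which may fill almost all of a simply connected plate, we construct a thickness profile with $0<h_0\le h\le h_1<\infty$ such that \emph{every} solution of the homogeneous plate equation satisfies
\[
\nabla^2w=0\quad\text{in }D,
\]
whatever material occupies $D$. If the ring rests on a small patch of soil, then $w=0$ in $D$, whatever soil lies under $D$. Thus the subgrade coefficient, the stiffness of an isotropic plate and the Lam\'e moduli of a plane body all fail to be identifiable (Corollaries \ref{cor1} and \ref{cor2}).

The difficulty is that one scalar coefficient, with fixed bounds, must act exactly on an infinite dimensional space of solutions. A counterexample to unique continuation concerns a single solution, and high contrast alone gives only approximate shielding. The proof has three ingredients.
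\begin{itemize}
\item A plane mechanism of hinged blocks approximates, in operator norm, any nonnegative compact perturbation of the Dirichlet-to-Neumann map of a homogeneous square (Proposition \ref{approx}).
\item A fixed point argument on a Whitney decomposition makes this exact for finitely many Cauchy data. Any such family with a symmetric positive definite energy matrix is realized by some thickness profile (Proposition \ref{exact}).
\item We use this freedom to make the plate reproduce exactly a finite element scheme on a mesh which is refined towards $\partial D$. An energy identity then gives the theorem.
\end{itemize}

The closest earlier result is the recent nonuniqueness theorem for bounded measurable scalar conductivities in dimension three \cite{OA}. There, a block realizing two Cauchy pairs is repeated in a nested way, so that each solution has one and the same average on a family of shrinking surfaces, and the conductivity is then changed by a multiplier. We take from that work the idea of testing an arbitrary solution against a few exactly prescribed fields, repeated on all scales. Its construction has no plane counterpart, by \cite{AP}, and the one given here is different. The cloaks of \cite{GLU} hide an open set, but they use degenerate anisotropic coefficients. Proposition \ref{approx} is inspired by the closure theorem of Camar-Eddine and Seppecher \cite{CS} in three dimensional elasticity and by the synthesis of plane spring networks in \cite{GMO}. Our crossing hinges correspond, through the Airy function, to the crossing springs used in \cite{GMO}. The finite element scheme is Morley's \cite{Mo}, combined with a smoothing operator of the kind used in \cite{VZ}. No result of these papers is needed in our proofs.

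Section \ref{Direct} fixes the notation and the direct problem. In Section \ref{Inverse} we state the main results and derive them from Proposition \ref{exact}. Sections \ref{SExact} and \ref{SApprox} contain the proofs of Propositions \ref{exact} and \ref{approx}.

\section{The direct problem}\label{Direct}

\subsection{Notation}

All functions are real valued. We write $\A$ for the space of affine functions on $\R^2$, $\Sy$ for the symmetric $2\times2$ matrices, $\cof A=(\mathrm{tr}A)I-A$ for $A\in\Sy$, and $1_U$ for the characteristic function of $U$.

Throughout, $\C$ is a fixed constant, symmetric, positive definite linear map of $\Sy$. The main example is the isotropic tensor $\C A=(1-\nu)A+\nu(\mathrm{tr}A)I$, $|\nu|<1$. We equip $L^2(U,\Sy)$ with
\[
\ip{E}{F}_U=\int_U\C E\cdot F,\qquad \|E\|_U^2=\ip EE_U .
\]
For $N$-tuples $S=(S_i)$, $E=(E_j)$, the symbol $\ip SE_U$ denotes the matrix with entries $\ip{S_i}{E_j}_U$. Matrices act on tuples as on column vectors.

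A field $S\in L^2(U,\Sy)$ is \emph{balanced} in $U$ if $\ip S{\nabla^2\zeta}_U=0$ for all $\zeta\in H_0^2(U)$. It is a \emph{self-stress} in $U$ if this holds for all $\zeta\in H^2(U)$. For a vector field $v\in H^1$ we set
\[
\Sigma[v]=\C^{-1}\cof\sym\nabla v,\qquad\text{so that}\qquad
\C\Sigma[v]\cdot\nabla^2\zeta=\nabla v\cdot\cof\nabla^2\zeta .
\]
The rows of $\cof\nabla^2\zeta$ are divergence free. Hence $\Sigma[v]$ is a self-stress in $U$ whenever $v$ has compact support in $U$.

\subsection{Formulation of the direct problem}

A \emph{plate tensor} is a bounded measurable field $\PP$ of symmetric, uniformly positive definite maps of $\Sy$. A \emph{stiffness} is a positive function $b$ with $b,1/b\in L^\infty$. The tensor $\PP=b\,\C$ describes a plate of thickness $h=(12b)^{1/3}$.

Let $\Omega$ be a bounded Lipschitz domain, $0\le k\in L^\infty(\Omega)$ and $f\in H^{-2}(\Omega)$. By the Lax--Milgram theorem, \eqref{direct} has a unique weak solution $w\in H_0^2(\Omega)$. When $k=0$ and $f=0$, the \emph{Dirichlet-to-Neumann map} of $\PP$ assigns to the boundary values of $w$ and $\partial w/\partial n$, where $w\in H^2(\Omega)$ solves the differential equation, the functional $\zeta\mapsto\int_\Omega\PP\nabla^2w\cdot\nabla^2\zeta$ on $H^2(\Omega)/H_0^2(\Omega)$.

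On a square $Q$ it is convenient to view this map as an operator on one Hilbert space. Let $\HH(Q)$ be the orthogonal complement of $\nabla^2H_0^2(Q)$ in $\nabla^2H^2(Q)$, and let $\pi_Q$ be the orthogonal projection of $L^2(Q,\Sy)$ onto $\HH(Q)$. Then
\begin{equation}\label{proj}
\ip SE_Q=\ip{\pi_QS}{E}_Q\quad\text{if $S$ is balanced in $Q$ and }E\in\nabla^2H^2(Q).
\end{equation}
Given a stiffness $b$ and $E\in\HH(Q)$, let $E^b$ minimize $\ip{bF}F_Q$ over $F\in E+\nabla^2H_0^2(Q)$. The field $bE^b$ is balanced, and we set
\[
\Lambda_bE=\pi_Q(bE^b).
\]
The operator $\Lambda_b$ is self-adjoint on $\HH(Q)$, the minimum equals $\ip{\Lambda_bE}E_Q$, and $\Lambda_1=I$. These notions are invariant under the unitary maps $E(x)\mapsto rE(x_0+rx)$, which we use to identify domains of the same shape.

\section{The inverse problem}\label{Inverse}

By a \emph{grid polygon} we mean the interior of a simple closed curve made of edges of a square grid. Every compact subset of a simply connected domain $\Omega$ lies in a grid polygon $D\Subset\Omega$.

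\begin{theo}\label{main}
Let $D$ be a grid polygon, $O$ an open neighbourhood of $\overline D$, and $k_0>0$. There exist a disc $Z\Subset O\setminus\overline D$ and a stiffness $b$ on $\R^2\setminus\overline D$, equal to one outside a compact subset of $O$ and smooth outside a closed null set, with the following property.

Let $\PP$ be any plate tensor in $O$ with $\PP=b\,\C$ in $O\setminus\overline D$, let $0\le k\in L^\infty(O)$, and let $w\in H^2_{loc}(O)$ be any solution to
\begin{equation}\label{hom}
\divrg(\divrg(\PP\nabla^2w))+kw=0\quad\text{in }O .
\end{equation}
\begin{itemize}
\item[(i)] If $k=0$ in $O$, then $w$ is affine in $D$.
\item[(ii)] If $k=k_01_Z$ in $O\setminus\overline D$, then $w=0$ in $D$.
\end{itemize}
\end{theo}

In the two corollaries, $\Omega$ is any bounded Lipschitz domain and $D\Subset O\Subset\Omega$.

\begin{cor}[The Winkler coefficient]\label{cor1}
Let $\PP=b\,\C$ in $\Omega\setminus\overline D$ and $\PP=\C$ in $D$. Let $k_1,k_2\in L^\infty(\Omega)$ be nonnegative, equal to each other outside $D$, and equal to $k_01_Z$ in $O\setminus\overline D$. Then, for every load $f\in H^{-2}(\Omega)$ vanishing in $O$, the corresponding solutions to \eqref{direct} coincide in the whole of $\Omega$.
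\end{cor}

\begin{cor}[Calder\'on's problem]\label{cor2}
\begin{itemize}
\item[(a)] All plate tensors which equal $b\,\C$ in $\Omega\setminus\overline D$ have the same Dirichlet-to-Neumann map on $\partial\Omega$.
\item[(b)] Let $\mu_0>0$, $\lambda_0+\mu_0>0$. There is a function $\gamma_0$ on $\Omega\setminus\overline D$, equal to one outside $O$ and bounded between positive constants, such that the Lam\'e systems
\[
\divrg\big(\gamma\,(2\mu_0\,\sym\nabla v+\lambda_0(\divrg v)I)\big)=0\quad\text{in }\Omega
\]
have the same displacement-to-traction map for all positive $\gamma$ with $\gamma,1/\gamma\in L^\infty(\Omega)$ and $\gamma=\gamma_0$ in $\Omega\setminus\overline D$.
\end{itemize}
\end{cor}

\begin{rem}
Corollary \ref{cor1} covers all concentrated forces outside $O$ at once, and it allows piecewise constant $k_1,k_2$ as in \cite{AMRV}. Some restriction on the position of the load is necessary, since the deflection is positive near a concentrated force \cite[Lemma 3.3]{AMRV}. Theorem \ref{main} also shows that cavities and rigid inclusions compactly contained in $D$ are undetectable.

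We do not claim that the common Dirichlet-to-Neumann map is that of a homogeneous plate. The stiffness $b$ is discontinuous, and the proof gives no explicit value for its contrast.
\end{rem}

We base the proof of Theorem \ref{main} on two auxiliary results. The first one allows us to move energy across an interface without creating any load.

\begin{lem}\label{transfer}
Let $\Delta$ be a disc of radius $r$, cut by a diameter into the halves $\Delta^\pm$, and let $N\ge1$. There exist $\beta_1,\dots,\beta_N\in C_c^\infty(\Delta)$, even with respect to the diameter, and self-stresses $\Sigma_1,\dots,\Sigma_N\in C_c^\infty(\Delta,\Sy)$ such that
\begin{equation}\label{dual}
\ip{\Sigma_i}{\nabla^2\beta_j}_{\Delta^\pm}=\pm\delta_{ij}.
\end{equation}
For given $N$ and given direction of $\Delta^+$, they can be taken of the form $r\hat\beta_j((x-x_0)/r)$ and $r^{-1}\hat\Sigma_j((x-x_0)/r)$, with $\hat\beta_j$, $\hat\Sigma_j$ fixed.
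\end{lem}

\begin{proof}
Take $r=1$ and coordinates in which $\Delta^+=\Delta\cap\{x_2>0\}$. For $\eta\in C_c^\infty(\Delta)$ and smooth $\zeta$, the divergence theorem gives
\[
\ip{\Sigma[(0,\eta)]}{\nabla^2\zeta}_{\Delta^\pm}=\mp\int_{\{x_2=0\}}\eta\,\partial_1^2\zeta .
\]
Choose even functions $\beta_j$ with disjoint supports, none vanishing identically on the diameter. Then take $\Sigma_j=\Sigma[(0,\eta_j)]$, with $\eta_j$ a suitable multiple of $\partial_1^2\beta_j$.
\end{proof}

We shall centre such discs $\Delta_\sigma$ on segments $\sigma$ which separate two cells of a partition. If $T$ is one of the two cells, we set $\varepsilon_{T,\sigma}=\pm1$ according as $T$ contains $\Delta_\sigma^\pm$.

\begin{prop}[Exact realization of Cauchy data]\label{exact}
Let $U$ be a bounded Lipschitz domain. For $i=1,\dots,N$, let $w_i^0\in H^2(U)$ have bounded Hessian and let $S_i^0\in L^\infty(U,\Sy)$ be balanced in $U$. Assume that
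\[
G^0=\ip{S^0}{\nabla^2w^0}_U\quad\text{is symmetric and positive definite.}
\]
Then there exist a stiffness $b$ on $U$, smooth outside a closed null set, and functions $w_i\in w_i^0+H_0^2(U)$ such that
\begin{equation}\label{realize}
\ip{b\nabla^2w_i}{\nabla^2\zeta}_U=\ip{S_i^0}{\nabla^2\zeta}_U\quad\text{for every }\zeta\in H^2(U).
\end{equation}
For fixed $U$ and $N$, the bounds on $b$ and $1/b$ are uniform over any family of data in which $(\nabla^2w^0,S^0)$ is bounded in $L^\infty$ and relatively compact in $L^2$, and $G^0\ge cI$ for a fixed $c>0$.
\end{prop}

Thus the $w_i$ solve the plate equation with prescribed Dirichlet and Neumann data. If the Dirichlet data are independent modulo $\A$, the condition on $G^0$ is also necessary, because \eqref{realize} gives $G^0=\ip{b\nabla^2w}{\nabla^2w}_U$. The proof is given in Section \ref{SExact}.

\begin{proof}[Proof of Theorem \ref{main}]
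Let $D^t$ be the set of points whose $\ell^\infty$-distance from $D$ is less than $t$. We choose the unit of length so that the mesh of the grid is an integer not less than $7$ and $D^3\Subset O$. This only changes the value of $k_0$. For $t\le3$, the boundary of $D^t$ is a simple closed polygon. Put $\mathcal R=D^2\setminus\overline D$. In Steps 1--4, $u$ is an arbitrary function in $H^2(D^2)$.

\step{Step 1. The mesh.}
For $j\ge0$, the $j$-th layer, between $\partial D^{2^{-j}}$ and $\partial D^{2^{1-j}}$, is a closed ring of square tiles of side $2^{-j}$. Join the centre of each tile to all the tile vertices on its boundary. This gives a locally finite conforming triangulation $\T$ of $\mathcal R$, with finitely many shapes up to translation and dilation. The diameter $r_T$ of $T\in\T$ is comparable to its distance from $D$.

Fix a tile of layer $0$ which has one side $\sigma_0$ on $\partial D^2$ and the opposite side on $\partial D^1$. Let $\T_0$ consist of the triangles in this tile and in the layers $j\ge1$. Any two of them can be joined within $\T_0$ by crossing sides, and they meet $\partial D^2$ only along $\sigma_0$.

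For a side $\sigma$, let $p_\sigma(u)\in\A$ have the same values as $u$ at the endpoints of $\sigma$, and the same mean normal derivative on $\sigma$. Write $p_0=p_{\sigma_0}$. The gradient of $p_\sigma(u)$ is the mean of $\nabla u$ on $\sigma$, so that
\begin{equation}\label{morley}
\int_T\nabla^2u=\sum_{\sigma\subset\partial T}|\sigma|\,\nabla p_\sigma(u)\otimes n_\sigma .
\end{equation}
Up to a factor, the only linear relation among the outer normals is $\sum|\sigma|n_\sigma=0$. Hence, if \eqref{morley} vanishes, the three gradients are equal. The three functions $p_\sigma(u)$ are then equal, since any two agree at a vertex.

Let $A_1,A_2,A_3$ be a basis of $\Sy$ with $\C A_l\cdot A_{l'}=\delta_{ll'}$. For $i=(T,l)\in\I=\T_0\times\{1,2,3\}$ we set
\[
T_i=T,\qquad\Theta_i=|T|^{-1/2}1_TA_l,\qquad y_i(u)=\ip{\Theta_i}{\nabla^2u}_T .
\]
The $\Theta_i$ are orthonormal, so $\sum_iy_i(u)^2<\infty$. By linearity and scaling, for two sides $\sigma,\sigma'$ of $T\in\T_0$,
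\begin{equation}\label{jump}
r_T^{-1}|p_\sigma(u)-p_{\sigma'}(u)|+|\nabla p_\sigma(u)-\nabla p_{\sigma'}(u)|\le C\sum_{T_i=T}|y_i(u)|\quad\text{in }T.
\end{equation}

\step{Step 2. A smooth interpolant.}
Let $\{\chi_a\}$ be a smooth partition of unity on $\overline{D^2}\setminus\overline D$, indexed by the vertices and subordinate to their open stars. We take it with scale invariant bounds on the derivatives, and with $\chi_a=1$ in a neighbourhood of $a$ of size comparable to the adjacent triangles.

If $a\notin\sigma_0$ is a vertex of $\T_0$, let $\sigma(a)$ be a side of $\T_0$ containing $a$. For every other vertex let $\sigma(a)=\sigma_0$. For each side $\sigma\ne\sigma_0$ of $\T_0$, let $\theta_\sigma$ be a rescaled copy of a fixed smooth function, supported near the midpoint of $\sigma$ and with mean normal derivative one on $\sigma$. Define
\begin{equation}\label{J}
Ju=\sum_a\chi_a\,p_{\sigma(a)}(u)+\sum_\sigma c_\sigma(u)\theta_\sigma,
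\end{equation}
where $c_\sigma(u)$ makes the mean normal derivatives of $Ju$ and $u$ on $\sigma$ equal. Then
\begin{equation}\label{Jprop}
Ju=p_0(u)\ \text{ near }\partial D^2,\qquad p_\sigma(Ju)=p_\sigma(u)\ \text{ for all sides $\sigma$ of }\T_0 .
\end{equation}

Given an integer $\rho$, let $\mathcal C_i$ be the set of triangles of $\T$ which can be reached from $T_i$ by crossing at most $\rho$ sides. Put
\[
\I_T=\{i\in\I:\ T\in\mathcal C_i\},\qquad y^T(u)=(y_i(u))_{i\in\I_T}.
\]
On a triangle $T$, the function $Ju$ depends on at most six of the $p_\sigma(u)$, and it equals their common value when they coincide. The corresponding sides can be connected through boundedly many triangles of $\T_0$, lying a bounded number of steps from $T$. Indeed, in the layers $j\ge2$ it suffices to turn around the vertices of $T$, and the other triangles are finite in number. By \eqref{jump}, we can therefore fix $\rho$ so that
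\begin{equation}\label{Jbound}
r_T|\nabla^2Ju|+r_T^2|\nabla^3Ju|\le C|y^T(u)|\quad\text{in }T,\ \text{ for every }T\in\T .
\end{equation}
The cardinalities $\#\mathcal C_i$ and $\#\I_T$ are uniformly bounded.

\step{Step 3. Sharing the energy.}
The field $\sum y_i(u)\Theta_i$ assigns the energy $y_i(u)^2$ to $T_i$ alone. To use Proposition \ref{exact} we must give a share of it to every triangle of $\mathcal C_i$.

For an interior side $\sigma$, common to $T$ and $T'$, put $\I_\sigma=\I_T\cap\I_{T'}$. Choose a disc $\Delta_\sigma$ centred on $\sigma$, of radius comparable to $|\sigma|$, whose closure meets no other side. We place it so close to an endpoint of $\sigma$ that $Ju$ is affine in $\Delta_\sigma$ for every $u$, and we take these discs disjoint. Let $\beta_{\sigma,i}$, $\Sigma_{\sigma,i}$, $i\in\I_\sigma$, be given by Lemma \ref{transfer}.

Since $\mathcal C_i$ is connected, we can send the amount $1/\#\mathcal C_i$ from $T_i$ to each of its triangles along a path. This gives numbers $\varphi_{\sigma,i}\in[-1,1]$, zero unless $i\in\I_\sigma$, such that
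\begin{equation}\label{share}
\delta_{T,T_i}+\sum_{\sigma\subset\partial T}\varepsilon_{T,\sigma}\varphi_{\sigma,i}=\frac1{\#\mathcal C_i}\quad\text{for }T\in\mathcal C_i .
\end{equation}
We define
\[
w^0(u)=Ju+\sum_\sigma\sum_{i\in\I_\sigma}y_i(u)\beta_{\sigma,i},\qquad
S^0(u)=\sum_{i\in\I}y_i(u)\Theta_i+\sum_\sigma\sum_{i\in\I_\sigma}\varphi_{\sigma,i}\,y_i(u)\Sigma_{\sigma,i}.
\]
The $\beta_{\sigma,i}$ are even across $\sigma$ and vanish near the vertices. So $w^0(u)$ also satisfies \eqref{Jprop}, and $y_i(w^0(u))=y_i(u)$ by \eqref{morley}. The field $S^0(u)$ is balanced in each triangle. From \eqref{dual} and \eqref{share} we obtain
\begin{equation}\label{gram}
\ip{S^0(u)}{\nabla^2w^0(u')}_T=\sum_{i\in\I_T}\frac{y_i(u)y_i(u')}{\#\mathcal C_i}.
\end{equation}
The series for $S^0(u)$ converges in $L^2(\mathcal R)$, and the $\Sigma_{\sigma,i}$ are self-stresses. Hence
\begin{equation}\label{work}
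\ip{S^0(u)}{\nabla^2u}_{\mathcal R}=\sum_{i\in\I}y_i(u)^2 .
\end{equation}

\step{Step 4. The stiffness in $\mathcal R$.}
By \eqref{Jbound}, the restrictions of $\nabla^2w^0(u)$ and $S^0(u)$ to $T$ are linear functions of $y^T(u)$. Choose $u_1,\dots,u_N$ so that the $y^T(u_l)$ form an orthonormal basis of the range of $y^T$. We apply Proposition \ref{exact} in $T$ to the data $w^0(u_l)$, $S^0(u_l)$.

By \eqref{gram} the energy matrix is symmetric and uniformly positive definite. After rescaling $T$ to unit size, there are finitely many shapes and finitely many values of $N$, and $\nabla^2w^0(u_l)$, $S^0(u_l)$ are uniformly bounded in $C^1$. The resulting stiffnesses therefore have uniform bounds, and together they define a stiffness $b$ on $\mathcal R$.

By linearity, for every $u$ we obtain $Wu\in H^2_{loc}(\mathcal R)$ such that, for each $T\in\T$,
\[
Wu-w^0(u)\in H_0^2(T),\qquad b\nabla^2Wu-S^0(u)\ \text{ is a self-stress in }T .
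\]
In particular $\ip{b\nabla^2Wu}{\nabla^2Wu}_T$ is given by \eqref{gram} with $u'=u$, so $\nabla^2Wu\in L^2(\mathcal R)$. By \eqref{work},
\begin{equation}\label{key}
\ip{b\nabla^2Wu}{\nabla^2u}_{\mathcal R}=\sum_{i\in\I}y_i(u)^2 .
\end{equation}

The function $z=Wu-u$ satisfies $p_\sigma(z)=0$ on all sides of $\T_0$. By Poincar\'e's inequality,
\[
r_T^{-2}\|z\|_{L^2(T)}+r_T^{-1}\|\nabla z\|_{L^2(T)}\le C\|\nabla^2z\|_T,\qquad T\in\T_0 .
\]
If we cut $z$ off across the $j$-th layer, we thus obtain functions which vanish near $\partial D$ and converge to $z$ in $H^2(\mathcal R)$ as $j\to\infty$. So $z$, extended by zero to $D$, belongs to $H^2(D^2)$. Setting $Wu=u$ in $D$ and recalling \eqref{Jprop}, we conclude that
\begin{equation}\label{test}
Wu-p_0(u)\in H_0^2(D^2).
\end{equation}

\step{Step 5. Proof of (i).}
Let $w$ solve \eqref{hom}, with $k=0$ in $\mathcal R$. We use $Ww-p_0(w)$ as a test function. By \eqref{key},
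\begin{equation}\label{energy}
\sum_{i\in\I}y_i(w)^2+\int_D\PP\nabla^2w\cdot\nabla^2w+\int_Dkw\,(w-p_0(w))=0 .
\end{equation}
If $k=0$ in $D$, then $\nabla^2w=0$ in $D$. This proves (i), however $b$ is defined outside $D^2$.

\step{Step 6. Proof of (ii).}
Fix a disc $Z\Subset D^3\setminus\overline{D^2}$ and put $U=D^3\setminus(\overline{D^2}\cup\overline Z)$. We set $b=1$ in $Z$ and outside $D^3$, and it remains to define $b$ in $U$. Let
\[
a(v,\zeta)=\ip{\nabla^2v}{\nabla^2\zeta}_Z+k_0\int_Zv\zeta .
\]
For $p\in\A$, let $v_p\in C^\infty(\overline Z)$ minimize $a(v,v)$ over $p+H_0^2(Z)$. Then $[p,p']=a(v_p,v_{p'})=a(v_p,p')$ is a scalar product on $\A$. Moreover, $a(v_p,\zeta)$ is an integral of $\zeta$ and $\nabla\zeta$ over $\partial Z$ against smooth densities. Therefore
\[
\ell_p(\zeta)=[p,p_0(\zeta)]-a(v_p,\zeta)
\]
defines a bounded functional on $W^{2,1}(U)$, which vanishes on $\A$ and on $H_0^2(U)$. By Poincar\'e's inequality and the Hahn--Banach theorem, $\ell_p(\zeta)=\ip{S_p}{\nabla^2\zeta}_U$ for a bounded balanced field $S_p$.

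Let $\chi\in C_c^\infty(D^3)$ equal $2$ near $\overline{D^2}$ and $1$ near $\overline Z$. Then $\ell_p(\chi p')=[p,p']$. So Proposition \ref{exact} applies to the data $\chi p$, $S_p$, with $p$ in a basis of $\A$. It yields $b$ in $U$ and, for each $p\in\A$, a function $\psi_p\in\chi p+H_0^2(U)$ with $\ip{b\nabla^2\psi_p}{\nabla^2\zeta}_U=\ell_p(\zeta)$ for all $\zeta\in H^2(U)$. Extended by $2p$ in $D^2$ and by $v_p$ in $Z$, it belongs to $H_0^2(D^3)$.

Let $w$ and $k$ be as in (ii). Testing \eqref{hom} with $\psi_p$ gives
\[
[p,p_0(w)]+2\int_Dkwp=0 .
\]
We take $p=p_0(w)$ and insert this in \eqref{energy}:
\[
\sum_{i\in\I}y_i(w)^2+\int_D\big(\PP\nabla^2w\cdot\nabla^2w+kw^2\big)+\tfrac12[p_0(w),p_0(w)]=0 .
\]
Every term vanishes. Thus $p_0(w)=0$ and $\nabla^2Ww=0$ in $D^2$. By \eqref{test}, $Ww=0$, and in particular $w=0$ in $D$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
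By (ii), the solution for $k_1$ vanishes in $D$, so it is also the solution for $k_2$. Likewise, by (i), a solution for one of the tensors in (a) is a solution for all of them, with the same field $\PP\nabla^2w$.

For (b) we may shrink $O$ and assume it simply connected. Let $\mathbb LA=2\mu_0A+\lambda_0(\mathrm{tr}A)I$, which commutes with $\mathrm{cof}$. Apply Theorem \ref{main} with $\C=\mathbb L^{-1}$ and put $\gamma_0=1/b$. If $v\in H^1$ solves the Lam\'e system, its stress is symmetric and divergence free. Hence $\gamma\,\mathbb L\,\sym\nabla v=\cof\nabla^2w$ in $O$ for an Airy function $w\in H^2_{loc}(O)$. The field $\gamma^{-1}\C\nabla^2w=\cof\sym\nabla v$ has zero double divergence, so $\nabla^2w=0$ in $D$ by (i). Thus $\sym\nabla v=0$ in $D$, and $v$ solves the system, with the same stress, for every choice of $\gamma$ in $D$.
\end{proof}

\section{Exact realization of Cauchy data}\label{SExact}

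The proof of Proposition \ref{exact} uses the following approximation result, proved in Section \ref{SApprox}, and a local parametrix.

\begin{prop}[Approximate realization]\label{approx}
Let $Q=(-1,1)^2$ and $\eta>0$. Let $\K$ be a set of compact, self-adjoint, nonnegative operators on $\HH(Q)$, which is compact in operator norm. There is a family of positive functions $b_K\in C^\infty(\overline Q)$, continuous in $K\in\K$ for the uniform norm, such that
\[
\|\Lambda_{b_K}-I-K\|\le\eta\quad\text{for every }K\in\K .
\]
\end{prop}

By compactness, $b_K$ and $1/b_K$ are uniformly bounded. Consequently $K\mapsto\Lambda_{b_K}$ is norm continuous.

\begin{lem}\label{param}
Let $Q$ be a square and $2Q$ its concentric double. There are bounded linear operators $\mathsf E_Q,\mathsf S_Q,\mathsf T_Q:L^2(Q,\Sy)\to L^2(2Q,\Sy)$, with $\mathsf T_Q$ compact, such that $\mathsf E_QR\in\nabla^2H_0^2(2Q)$, $\mathsf S_QR$ is a self-stress in $2Q$, and
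\[
\mathsf S_QR-\mathsf E_QR=R+\mathsf T_QR,
\]
where $R$ is extended by zero.
\end{lem}

\begin{proof}
For $\xi\ne0$, the space $\Sy$ is the $\C$-orthogonal sum of $\R\,\xi\otimes\xi$ and of the plane $\{\C^{-1}\cof\sym(a\otimes\xi):a\in\R^2\}$. Expanding in Fourier series on $2Q$, we get $R=\overline R+\Sigma[v]-\nabla^2z$. Here $\overline R$ is the mean of $R$, and $v\in H^1$, $z\in H^2$ are bounded linear functions of $R$. Take $\chi\in C_c^\infty(2Q)$ equal to one on $Q$, and set $\mathsf E_QR=\nabla^2(\chi z)$, $\mathsf S_QR=\Sigma[\chi v]$. The remainder $\mathsf T_Q$ is bounded from $L^2$ to $H^1$, hence compact.
\end{proof}

We fix these operators on one square and transport them to the others by translation and dilation.

\begin{proof}[Proof of Proposition \ref{exact}]
We shall choose a stiffness $b_{K_Q}$ in each Whitney square $Q$ of $U$. The error made in Proposition \ref{approx} is treated as an unknown $R_Q$, which is compensated in advance and then determined by a fixed point theorem.

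\step{Step 1. Whitney squares.}
Decompose $U$ into dyadic squares $Q$, of side $r_Q$, with $\mathrm{diam}\,Q\le\mathrm{dist}(Q,\partial U)\le4\,\mathrm{diam}\,Q$; see \cite[Chapter VI]{St}. Then $2Q\subset U$, and $2Q$ meets boundedly many squares, all of comparable size. Two squares are \emph{neighbours} if their closures share a segment $\sigma$, which is then a side of the smaller one.

Fix a square $Q_0$. Since $U$ is Lipschitz, the centre of any $Q$ can be joined to that of $Q_0$ by a curve along which the distance from $\partial U$ is at least a constant times the length travelled. So we can fix a chain of distinct neighbours from $Q$ to $Q_0$, each member $Q'$ of which satisfies $Q\subset CQ'$. Again because $U$ is Lipschitz, a disc of radius $s\ge r$ contains at most $Cs/r$ squares of side $r$. We put
\[
\omega_Q=r_Q^{3/4},\qquad\omega_\sigma=|\sigma|^{3/4},
\]
and obtain
\begin{equation}\label{carleson}
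\sum_{Q\subset CQ'}\omega_Q^2\le C'\omega_{Q'}^2,\qquad\sum_Q\omega_Q^2<\infty .
\end{equation}
Let $\Delta_\sigma$ be the disc of radius $|\sigma|/100$ centred at the midpoint of $\sigma$. These discs are disjoint. Let $\beta_\sigma$, $\Sigma_\sigma$ be the $N$-tuples given by Lemma \ref{transfer}.

Suppose that $N\times N$ matrices $d_Q$, $Q\ne Q_0$, satisfy $|d_Q|\le M\omega_Q^2$. Let $\Phi_\sigma$ be the sum of $\pm d_Q$ over the squares $Q$ whose chain crosses $\sigma$, with the plus sign if it goes from the side of $\Delta_\sigma^+$ to that of $\Delta_\sigma^-$. By \eqref{carleson} this series converges absolutely, and
\begin{equation}\label{flow}
|\Phi_\sigma|\le CM\omega_\sigma^2,\qquad\sum_{\sigma\subset\partial Q}\varepsilon_{Q,\sigma}\Phi_\sigma=d_Q\quad\text{for }Q\ne Q_0 .
\end{equation}

\step{Step 2. Trial fields.}
Consider
\[
\mathcal X=\{R=(R_Q)_Q:\ R_Q\in\HH(Q)^N,\ \|R_Q\|_Q\le\omega_Q\}.
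\]
With the product of the weak topologies, $\mathcal X$ is convex, compact and metrizable. All bounds below are uniform in $R\in\mathcal X$. For a constant $A$ to be chosen, let
\[
E^1=\nabla^2w^0+A\sum_\sigma\omega_\sigma\nabla^2\beta_\sigma,\qquad E=E^1+\sum_Q\mathsf E_QR_Q .
\]
By \eqref{carleson} the series converge in $L^2(U)$, so $E\in\nabla^2w^0+\nabla^2H_0^2(U)^N$. Since $\|\nabla^2w^0\|_Q\le Cr_Q\le C\omega_Q$, \eqref{dual} gives
\[
m_\sigma:=\ip{\Sigma_\sigma}E_{\Delta_\sigma^+}=-\ip{\Sigma_\sigma}E_{\Delta_\sigma^-}=\omega_\sigma\,(AI+O(1)),
\]
where the term $O(1)$ does not depend on $A$. We fix $A$ so large that $|m_\sigma^{-1}|\le\omega_\sigma^{-1}$ for all $\sigma$. Then, for some constant $C_0$,
\begin{equation}\label{Ebound}
\|E\|_Q\le C_0\,\omega_Q .
\end{equation}

For a second constant $\lambda>0$, put
\[
\widetilde F=\lambda S^0-E^1+\sum_Q\mathsf T_QR_Q,\qquad d_Q=\omega_Q^2I-\ip{\pi_Q\widetilde F}E_Q .
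\]
We have $|d_Q|\le C(1+\lambda)\omega_Q^2$. With the corresponding matrices $\Phi_\sigma$, define
\[
X=\sum_\sigma\Phi_\sigma m_\sigma^{-1}\Sigma_\sigma,\qquad
S=\lambda S^0+\sum_Q\mathsf S_QR_Q+X,\qquad F_Q=\pi_Q(\widetilde F+X).
\]
Here $|\Phi_\sigma m_\sigma^{-1}|\le C(1+\lambda)\omega_\sigma$. The series converge in $L^2(U)$, and $S-\lambda S^0$ is a tuple of self-stresses in $U$. In particular $\ip SE_U=\lambda G^0$. By Lemma \ref{param},
\begin{equation}\label{split}
\pi_QS=\pi_QE+F_Q+R_Q\quad\text{for every }Q .
\end{equation}

Let $G_Q=\ip{F_Q}E_Q$. For $Q\ne Q_0$, \eqref{proj} and \eqref{flow} give $\ip{\pi_QX}E_Q=d_Q$, whence
\[
G_Q=\omega_Q^2I\quad\text{for }Q\ne Q_0 .
\]
Pairing \eqref{split} with $E$ and summing over $Q$, we find
\begin{equation}\label{root}
G_{Q_0}=\lambda G^0-\sum_Q\ip{\pi_QE+R_Q}E_Q-\sum_{Q\ne Q_0}\omega_Q^2I .
\end{equation}
The two sums are bounded and do not depend on $\lambda$. We fix $\lambda$ so large that $\sym G_{Q_0}\ge\omega_{Q_0}^2I$.

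\step{Step 3. The target operators.}
Define nonnegative self-adjoint operators of finite rank on $\HH(Q)$ by
\[
K_Q=\sum_{i,j=1}^N\big((\sym G_Q)^{-1}\big)_{ij}\,\ip{F_{Q,j}}{\,\cdot\,}_Q\,F_{Q,i}.
\]
Directly from the definition,
\begin{equation}\label{KF}
K_Q\pi_QE=F_Q\quad\text{whenever $G_Q$ is symmetric.}
\end{equation}
Identify all squares with $(-1,1)^2$. We claim that the tuples $\omega_Q^{-1}F_Q$ lie in a compact set independent of $Q$ and $R$. They are sums of boundedly many terms of three kinds.
\begin{itemize}
\item Those coming from $\beta_\sigma$ and $\Sigma_\sigma$ are bounded in a fixed finite dimensional space.
\item Those coming from $\mathsf T_{Q'}R_{Q'}$ are images of bounded sets under finitely many compact operators, since $Q'$ has finitely many possible positions relative to $Q$.
\item Those coming from $S^0$ and $\nabla^2w^0$ have norm $O(r_Q^{1/4})$. As only finitely many squares exceed any given size, they form a totally bounded set.
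\end{itemize}
This proves the claim. Since $0\le\omega_Q^2(\sym G_Q)^{-1}\le I$, all the $K_Q$ belong to one norm compact set $\K$ of nonnegative operators of rank at most $N$.

\step{Step 4. The fixed point.}
Apply Proposition \ref{approx} to $\K$ with $\eta=1/C_0$, write $b_Q=b_{K_Q}$, and set
\[
\Psi(R)_Q=(\Lambda_{b_Q}-I-K_Q)\pi_QE .
\]
By \eqref{Ebound}, $\Psi$ maps $\mathcal X$ into itself.

To check continuity, take a convergent sequence in $\mathcal X$. On each square, $E$ and $\widetilde F$ depend on finitely many components of $R$. So $E$ converges weakly there, and $\widetilde F$ converges strongly by the compactness of the $\mathsf T_Q$. Hence $m_\sigma$ and $d_Q$ converge, and so does $\Phi_\sigma$ by dominated convergence. It follows that $F_Q$, $G_Q$, $K_Q$ and $\Lambda_{b_Q}$ converge in norm, and that $\Psi(R)_Q$ converges weakly, each to its value at the limit point.

By the Schauder--Tychonoff theorem, $\Psi$ has a fixed point $R$. For this $R$, every matrix $\ip{R_Q}E_Q$ is symmetric, because $\Lambda_{b_Q}-I-K_Q$ is self-adjoint. By \eqref{root}, $G_{Q_0}$ is symmetric as well. Therefore \eqref{split} and \eqref{KF} give
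\begin{equation}\label{match}
\pi_QS=\Lambda_{b_Q}\pi_QE\quad\text{for every }Q .
\end{equation}

In each $Q$, replace $E$ by $(\pi_QE)^{b_Q}$. This adds an element of $\nabla^2H_0^2(Q)^N$ of norm at most $C\omega_Q$. By \eqref{carleson}, the result is $\nabla^2w$ for some $w\in w^0+H_0^2(U)^N$. By \eqref{proj} and \eqref{match}, for every $\zeta\in H^2(U)$,
\[
\sum_Q\ip{b_Q\nabla^2w_i}{\nabla^2\zeta}_Q=\ip{S_i}{\nabla^2\zeta}_U=\lambda\ip{S_i^0}{\nabla^2\zeta}_U .
\]
So \eqref{realize} holds with $b=b_Q/\lambda$ in $Q$.

Finally, for a family of data as in the statement, the same $A$, $C_0$, $\lambda$ and $\K$ serve for all members. The relative compactness in $L^2$ is used for the third kind of terms in Step 3. This gives the uniform bounds.
\end{proof}

\section{Approximate realization by hinged blocks}\label{SApprox}

In this section $Q=(-1,1)^2$. Let $Q''\Subset Q$ be a concentric square and $V=Q\setminus\overline{Q''}$. We denote by $\mathcal L(Q'')$ the class of self-adjoint operators $\Lambda$ on $\HH(Q)$ of the form
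\[
\ip{\Lambda\nabla^2w}{\nabla^2w}_Q=\min\big\{\|\nabla^2u\|_V^2+\mathfrak e(u):\ u\in H^2(V),\ u=w,\ \nabla u=\nabla w\text{ on }\partial Q\big\}.
\]
Here $\mathfrak e$ is any bounded nonnegative quadratic form which vanishes on $\A$ and depends only on the traces of $u$, $\nabla u$ on $\partial Q''$. It represents the energy of an arbitrary structure placed in $Q''$.

\begin{lem}\label{collar}
The class $\mathcal L(Q'')$ is bounded. If $\Lambda_n,\Lambda\in\mathcal L(Q'')$ and $\ip{\Lambda_nE}E_Q\to\ip{\Lambda E}E_Q$ for every $E\in\HH(Q)$, then $\|\Lambda_n-\Lambda\|\to0$.
\end{lem}

\begin{proof}
Take a square $Q'''$ with $Q''\Subset Q'''\Subset Q$, and $\chi\in C_c^\infty(Q''')$ equal to one near $\overline{Q''}$. Write $E\in\HH(Q)$ as $\nabla^2w$, with $\|w\|_{H^2(Q''')}\le C\|E\|_{Q'''}$. The competitor $(1-\chi)w$ shows that $\|\Lambda\|\le C$.

Let $u'$ be the minimizer for another datum $E'$, extended to $H^2(Q)$ with $\|\nabla^2u'\|_Q\le C\|E'\|_Q$. By the Euler equation, and since $E$ is balanced,
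\[
\ip{\Lambda E'}E_Q=\ip{\nabla^2u'}{\nabla^2((1-\chi)w)}_Q=\ip{E'}E_Q-\ip{\nabla^2u'}{\nabla^2(\chi w)}_Q .
\]
Hence $\|(\Lambda-I)E\|_Q\le C\|E\|_{Q'''}$, uniformly in the class. By interior regularity, restriction to $Q'''$ is a compact operator on $\HH(Q)$. So for every $\epsilon>0$ there is an orthogonal projection $\Pi$ of finite rank with $\|(\Lambda_n-\Lambda)(I-\Pi)\|\le\epsilon$ for all $n$. By self-adjointness, $\|\Lambda_n-\Lambda\|\le\|\Pi(\Lambda_n-\Lambda)\Pi\|+2\epsilon$, and the first term tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
We make finitely many successive approximations of $I+K$, each with an arbitrarily small error in norm, uniformly in $K$. Each parameter is fixed before the next one is introduced.

\step{Step 1. Localization.}
The minimum of $\|F\|_Q^2+\ip{K\pi_QF}F_Q$ over $E+\nabla^2H_0^2(Q)$ is $\ip{(I+K)E}E_Q$. Let $Q'=\theta Q$, $\theta<1$, and $\widetilde K=1_{Q'}K\pi_Q1_{Q'}$. By compactness, $\widetilde K\to K\pi_Q$ in norm as $\theta\to1$, uniformly on $\K$. We may thus fix $\theta$ and replace $I+K$ by the operator $\Lambda'(K)$ obtained by minimizing
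\begin{equation}\label{func}
\|\nabla^2u\|_Q^2+\ip{\widetilde K\nabla^2u}{\nabla^2u}_Q
\end{equation}
with given Dirichlet data on $\partial Q$.

Fix $Q''$ with $Q'\Subset Q''\Subset Q$. From now on all operators belong to $\mathcal L(Q'')$. They are minima of functionals which change by a factor close to one when $K$ changes slightly, uniformly in the parameter that is sent to its limit. So they are equicontinuous in $K$. By Lemma \ref{collar} and the compactness of $\K$, it suffices at each step to prove convergence of the minimum values for fixed $K$ and fixed Dirichlet data.

\step{Step 2. Finitely many contacts.}
Divide each side of $Q'$ into equal segments of length $\ell$, $m$ segments in all. Let $B_1,\dots,B_m$, in cyclic order, be the closed discs of radius $\ell/4$ centred at their midpoints. We call them \emph{pads}. Define $\Lambda_m(K)$ by minimizing \eqref{func} over the functions $u\in H^2(Q\setminus\partial Q')$ which coincide with an affine function on each pad. Thus the pads are rigid, and the plate is cut along the rest of $\partial Q'$.

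We claim that $\Lambda_m(K)\to\Lambda'(K)$ as $m\to\infty$. For the upper bound, by density it suffices to consider a competitor $u\in H^2(Q)$ which is smooth inside $Q$. On each pad replace $u$ by its first order Taylor polynomial, using a cut-off in the concentric disc of radius $\ell/3$. This changes $\nabla^2u$ by a bounded amount on a set of area $O(1/m)$.

For the lower bound, let $u_m$ be minimizers. They are bounded in $H^2(Q\setminus\overline{Q'})$, and in $H^2(Q')$ modulo $\A$. The inner and outer traces of $u_m$ and $\nabla u_m$ agree on $\partial Q'\cap\bigcup B_j$, whose characteristic function tends weakly to $1/2$. Hence $u_m$ is bounded in $H^2(Q')$. By compactness of the traces in $L^2(\partial Q')$, any weak limit belongs to $H^2(Q)$. Lower semicontinuity proves the claim.

Fix $m$, and let $Y=\A^m/\A$, where $\A$ is embedded diagonally. For a nonnegative quadratic form $q$ on $Y$, let $\Lambda[q]$ be obtained by minimizing
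\[
\|\nabla^2u\|_{Q\setminus\overline{Q'}}^2+q(a)
\]
over $a\in\A^m$ and $u\in H^2(Q\setminus\overline{Q'})$ with $u=a_j$ on $B_j\setminus\overline{Q'}$. Minimizing first in $Q'$, we see that $\Lambda_m(K)=\Lambda[q_K]$, with $q_K$ positive definite on $Y$ and continuous in $K$. If $q/q_K$ is close to one, then $\Lambda[q]$ is close to $\Lambda[q_K]$.

\step{Step 3. Decomposition of $q_K$.}
Fix coordinates in $Y$. Every positive definite matrix is interior to a simplex with positive definite vertices. Using barycentric coordinates, the spectral decomposition of the vertices and a partition of unity on $\K$, as in \cite{Na}, we can write
\[
q_K^{-1}=\sum_{r=1}^nt_r(K)\,\alpha^r\otimes\alpha^r,
\]
with fixed $\alpha^r\in\A^m$ spanning $Y$, and continuous $t_r\ge0$. At the cost of a small error, we add a small positive constant to each $t_r$. It then suffices to approximate $\Lambda[q^t]$, $t=t(K)$, where
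\begin{equation}\label{qt}
q^t(a)=\min\Big\{\sum_{r=1}^n\frac{c_r^2}{t_r}:\ a=\sum_{r=1}^nc_r\alpha^r\text{ in }Y\Big\}
\end{equation}
is the form with matrix $(\sum t_r\alpha^r\otimes\alpha^r)^{-1}$.

\step{Step 4. A crease pattern.}
We divide $Q'$ into polygonal faces, and construct continuous functions $\phi_1,\dots,\phi_n$, affine on each face, such that:
\begin{itemize}
\item[(a)] $\phi_r=\alpha_j^r$ on $B_j\cap Q'$, and these half-discs lie in distinct faces;
\item[(b)] every continuous function which is affine on each face belongs to $\A+\mathrm{span}\{\phi_r\}$;
\item[(c)] there are edges $e_1,\dots,e_n$ such that $\nabla\phi_{r'}$ jumps across $e_r$ if and only if $r'=r$.
\end{itemize}

The rays from the origin through the subdivision points of $\partial Q'$ miss the pads. So we can choose $3m+3$ distinct rays from the origin which miss the pads: three \emph{ordinary} rays between each two consecutive pads, and three \emph{special} rays which positively span the plane. Let $g$ be the Minkowski functional of a triangle with vertices on the special rays, so small that $\{g\le n+1\}$ lies in $Q'$ and misses the pads.

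In each ordinary triple, translate one ray slightly sideways. The affine functions defining the three lines are then a basis of $\A$. If the translations are small, the rays meet $Q^*=\overline{Q'}\cap\{g\ge1/2\}$ in disjoint segments, the \emph{spokes}, which miss the pads and along which $g$ is strictly increasing.

Expand $\alpha_{j+1}^r-\alpha_j^r$ in the basis belonging to the triple between $B_j$ and $B_{j+1}$, with indices modulo $m$. Adding one term at each ordinary spoke, we obtain a continuous function $\psi_r$ on $Q^*$, affine between consecutive ordinary spokes and equal to $\alpha_j^r$ on $B_j\cap Q'$. For small $\epsilon>0$ the sets
\[
\Gamma_r=\{x\in Q^*:\ g(x)+\epsilon\psi_r(x)=r\},\qquad r=1,\dots,n,
\]
are disjoint nested closed polygons. Each has one vertex on each spoke, and its edges are transversal to the spokes they meet.

The crease pattern consists of these polygons, of the ordinary spokes outside $\Gamma_1$, and of the special rays inside $\Gamma_n$. We set
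\[
\phi_r=\psi_r\ \text{ outside }\Gamma_r,\qquad\phi_r=(r-g)/\epsilon\ \text{ inside }\Gamma_r,
\]
and let $e_r$ be any edge of $\Gamma_r$. Properties (a) and (c) are clear.

To prove (b), let $u$ be continuous and affine on each face. The jump of $\nabla u$ across an edge is normal to that edge, and the jumps around an interior vertex sum to zero. After subtracting a combination of the $\phi_r$, we may assume that there is no jump across any $e_r$. Suppose that the jump vanishes across one edge of $\Gamma_r$. The jump across the next edge is then normal both to that edge and to the spoke through the common vertex, so it vanishes too. Thus there are no jumps across the polygons. The jump is consequently constant along each ordinary or special crease. It vanishes where that crease ends, on $\Gamma_1$ or on $\Gamma_n$ respectively. Hence $u$ is affine.

\step{Step 5. Elastic hinges.}
For small $\tau>0$, shrink each face to the \emph{block} formed by its points at distance at least $\tau$ from its boundary. Across each edge $e$ of the pattern place a \emph{link} $L_e$, the rectangle of width $2\tau$ whose midline is the middle third of $e$. The links are disjoint and miss the pads. Each link joins two blocks, and each pad overlaps exactly one block.

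Use coordinates in which $e\subset\{x_2=0\}$, and write $p\in\A$ as $p=\bar p(x_1)+\vartheta x_2$. Let $\mathcal E_e(p)$ be the least value of $\|\nabla^2u\|_{L_e}^2$ among the functions which agree to first order with $0$ on $x_2=-\tau$ and with $p$ on $x_2=\tau$. Such functions satisfy
\[
\int_{-\tau}^\tau\partial_2^2u\,dx_2=\vartheta,\qquad\int_{-\tau}^\tau x_2\,\partial_2^2u\,dx_2=-\bar p(x_1).
\]
The Cauchy--Schwarz inequality, and a competitor $\chi(x_2/\tau)p$ with a fixed cut-off $\chi$, give
\begin{equation}\label{link}
c\,(\tau^{-1}\vartheta^2+\tau^{-3}|\bar p|^2)\le\mathcal E_e(p)\le C\,(\tau^{-1}\vartheta^2+\tau^{-3}|\bar p|^2),
\end{equation}
where $|\bar p|$ is a fixed norm. Hence $\kappa_e=\min\{\mathcal E_e(p):\vartheta=1\}$ is comparable to $\tau^{-1}$, and it is attained at some $x_2+\bar p_e$ with $\bar p_e=O(\tau)$.

Let $\vartheta_r\ne0$ be the jump of the normal derivative of $\phi_r$ across $e_r$. We give the link $L_{e_r}$ the stiffness $(t_r\vartheta_r^2\kappa_{e_r})^{-1}$, and every other link the stiffness $\tau^2$. A \emph{configuration} assigns an affine function to each block. Its energy is the sum, over the links, of the stiffness times $\mathcal E_e(p)$, where $p$ is the difference of the functions on the two adjacent blocks. Let $q^{t,\tau}(a)$ be the least energy of a configuration which equals $a_j$ on the block meeting $B_j$, for every $j$. We claim that
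\begin{equation}\label{hinge}
q^{t,\tau}(a)\to q^t(a)\quad\text{as }\tau\to0 .
\end{equation}

Along configurations of bounded energy, \eqref{link} shows that $\bar p\to0$ on every edge and that $\vartheta$ is bounded on each $e_r$. By (b) and (c), these quantities and $a_1$ determine the configuration. So the configurations are bounded, and any limit is continuous across the edges. It therefore has the form $\sum c_r\phi_r$ plus an affine function, with $a=\sum c_r\alpha^r$ in $Y$ by (a). By the definition of $\kappa_{e_r}$, the lower limit of the energy is at least $\sum c_r^2/t_r\ge q^t(a)$.

Conversely, take $c_r$ optimal in \eqref{qt} and the corresponding configuration. For each $r$, add $\pm c_r\vartheta_r\bar p_{e_r}=O(\tau)$ on all the blocks inside $\Gamma_r$, choosing the sign so that the difference across $e_r$ becomes $c_r\vartheta_r(x_2+\bar p_{e_r})$. This affects neither the pads nor the differences across the other $e_{r'}$. The link $L_{e_r}$ now has energy exactly $c_r^2/t_r$, and by \eqref{link} the remaining links have energy $O(\tau)$. This proves \eqref{hinge}. Since $Y$ is finite dimensional, we may fix $\tau$ and replace $q^t$ by $q^{t,\tau}$.

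\step{Step 6. Finite contrast.}
For $s>1$ define $b^s_K$ as follows. It equals $s$ on the pads and the blocks, and it has the values of Step 5, with $t=t(K)$, on the links. It equals $1$ on the rest of $Q\setminus Q'$, and $1/s$ on the rest of $Q'$.

The interior of the union of $Q\setminus Q'$, the pads, the blocks and the links is a connected Lipschitz domain $Q_\sharp$. A minimizer for $\Lambda[q^{t,\tau}]$ defines a function in $H^2(Q_\sharp)$ which is affine on the pads and the blocks. Extend it to $H^2(Q)$. Its energy for $b_K^s$ exceeds the minimum for $\Lambda[q^{t,\tau}]$ by $O(1/s)$. Conversely, the minimizers for $b_K^s$ are bounded in $H^2(Q_\sharp)$, and their weak limits as $s\to\infty$ are affine on the pads and the blocks. By lower semicontinuity, $\Lambda_{b_K^s}\to\Lambda[q^{t,\tau}]$.

Finally, fix $s$, extend $b_K^s$ by one outside $Q$, and mollify it. The mollified functions keep the same bounds, equal one outside $Q''$, and converge almost everywhere, so the minimum values converge once more. For a sufficiently small mollification radius, independent of $K$, we obtain the required $b_K$. It depends continuously on $K$ in the uniform norm because $t(K)$ is continuous and positive.
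\end{proof}

\begin{thebibliography}{99}

\bibitem{AMRSV} G. Alessandrini, A. Morassi, E. Rosset, E. Sincich, S. Vessella, Stable determination of the Winkler subgrade coefficient in a nanoplate, arXiv:2408.13625.

\bibitem{AMRV} G. Alessandrini, A. Morassi, E. Rosset, S. Vessella, Global stability for an inverse problem in soil-structure interaction, arXiv:1502.04842.

\bibitem{AP} K. Astala, L. P\"aiv\"arinta, Calder\'on's inverse conductivity problem in the plane, Ann. of Math. 163 (2006), 265--299.

\bibitem{CS} M. Camar-Eddine, P. Seppecher, Determination of the closure of the set of elasticity functionals, Arch. Ration. Mech. Anal. 170 (2003), 211--245.

\bibitem{GLU} A. Greenleaf, M. Lassas, G. Uhlmann, On nonuniqueness for Calder\'on's inverse problem, Math. Res. Lett. 10 (2003), 685--693.

\bibitem{GMO} F. Guevara Vasquez, G. W. Milton, D. Onofrei, Complete characterization and synthesis of the response function of elastodynamic networks, J. Elasticity 102 (2011), 31--54.

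\bibitem{Ik} M. Ikehata, An inverse problem for the plate in the Love--Kirchhoff theory, SIAM J. Appl. Math. 53 (1993), 942--970.

\bibitem{IY} O. Yu. Imanuvilov, M. Yamamoto, Global uniqueness in inverse boundary value problems for the Navier--Stokes equations and Lam\'e system in two dimensions, Inverse Problems 31 (2015), 035004.

\bibitem{LNUW} C.-L. Lin, G. Nakamura, G. Uhlmann, J.-N. Wang, Quantitative strong unique continuation for the Lam\'e system with less regular coefficients, Methods Appl. Anal. 18 (2011); arXiv:1005.3382.

\bibitem{MRV} A. Morassi, E. Rosset, S. Vessella, Stable determination of a rigid inclusion in an anisotropic elastic plate, arXiv:1111.0604.

\bibitem{Mo} L. S. D. Morley, The triangular equilibrium element in the solution of plate bending problems, Aeronaut. Quart. 19 (1968), 149--169.

\bibitem{NU} G. Nakamura, G. Uhlmann, Identification of Lam\'e parameters by boundary measurements, Amer. J. Math. 115 (1993), 1161--1187.

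\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.

\bibitem{OA} OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, September 2026, github.com/openai/math.

\bibitem{St} E. M. Stein, Singular Integrals and Differentiability Properties of Functions, Princeton University Press, 1970.

\bibitem{VZ} A. Veeser, P. Zanotti, Quasi-optimal nonconforming methods for symmetric elliptic problems. II: Overconsistency and classical nonconforming elements, SIAM J. Numer. Anal. 57 (2019), 266--292.

\end{thebibliography}

\end{document}
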